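\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\p}{\partial}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\dd}{\mathsf{d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Sums of Steklov Eigenfunctions]{On the Lebeau--Robbiano Inequality for Sums of Steklov Eigenfunctions: Rough, Smooth and Quasi-Analytic Boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Lebeau--Robbiano spectral inequality for the Dirichlet-to-Neumann map of a Euclidean domain. We show that it is false for smooth boundaries in every dimension: after an arbitrarily small perturbation of any smooth domain, a nontrivial finite sum of Steklov eigenfunctions vanishes on a prescribed proper closed part of the boundary. For Baire generic smooth domains the spectral constant exceeds any given rate. In contrast, we prove the inequality with the constant $e^{C\lambda}$ whenever the observed part of the boundary is quantitatively rough, which holds almost surely after a random $C^{k,\alpha}$ perturbation. Among Denjoy--Carleman classes, unique continuation for finite sums holds precisely in the quasi-analytic ones. Counterexamples also arise from small changes of density for general nonlocal elliptic operators, including the fractional Laplacian.
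\end{abstract}
\keywords{Spectral inequality, Steklov eigenfunctions, quantitative unique continuation, nonlocal operators, free boundaries}
\subjclass[2020]{35B60, 35P20, 35R35, 58J40}

\maketitle
\tableofcontents

\section{Introduction}

This article is concerned with the extent to which a finite sum of eigenfunctions of a nonlocal elliptic operator is controlled by its values on a small open set. Let $\Omega\subset\R^{n+1}$, $n\geq1$, be a bounded domain with connected boundary $M$ and outer unit normal $\nu$. Given $u$ on $M$, we solve
\[
\Delta U=0\mbox{ in }\Omega,\qquad U=u\mbox{ on }M,
\]
and set $\Lambda u:=\p_\nu U$. The eigenfunctions of the Dirichlet-to-Neumann map $\Lambda$ are the Steklov eigenfunctions. We write $E_\lambda$ for the span of those with eigenvalue at most $\lambda$ and, for $\omega\subset M$,
\[
\mathcal C_\Omega(\lambda,\omega):=\sup_{0\neq u\in E_\lambda}\frac{\|u\|_{L^2(M)}}{\|u\|_{L^2(\omega)}}\in[1,\infty].
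\]
The question is whether, for open $\omega\neq\emptyset$, there is a constant $C=C(\Omega,\omega)$ such that
\begin{equation}\label{eq:SI}
\mathcal C_\Omega(\lambda,\omega)\leq e^{C\lambda}\quad\mbox{for all }\lambda\geq1.
\end{equation}

If $\Lambda$ is replaced by $\sqrt{-\Delta_M}$, which has the same principal symbol, then \eqref{eq:SI} is the spectral inequality originating in the work of Lebeau and Robbiano \cite{LR}, see \cite{LZ}, \cite{JL}. It holds on every smooth, closed, connected manifold, extends the lower bounds of Donnelly and Fefferman \cite{DF} from single eigenfunctions to sums, and is a basic tool in control theory.

Its extension to elliptic pseudodifferential operators is described as an open problem in the preprint \cite{Car}, whose first version announces a general affirmative answer. Some restriction is certainly needed, since a smoothing perturbation of finite rank turns any given test function into an eigenfunction. The substantial question concerns operators whose individual eigenfunctions do obey Donnelly--Fefferman bounds.

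The Dirichlet-to-Neumann map is the standard example of such an operator. Boundary doubling estimates for single Steklov eigenfunctions were first proved by Bellova and Lin \cite{BL}. They were sharpened by Zhu \cite{Zhu} and, on balls whose size does not depend on the eigenvalue, by R\"uland \cite{Ru}. In these results the eigenvalue equation turns smallness of $u$ on $\omega$ into smallness of both Cauchy data of $U$. No such relation is available for sums.

For real analytic $M$ one can do without it. The eigenfunctions then extend to a fixed complex neighbourhood of $M$ with bounds exponential in the eigenvalue (\cite[Proposition 2]{Zel}, \cite[Proposition 6.1]{Ru}). Summing these bounds and applying the three circles theorem gives \eqref{eq:SI}. Without analyticity, to the best of our knowledge, it was not known whether $\mathcal C_\Omega(\lambda,\omega)$ is even finite.

\subsection{The Main Results}
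It turns out that the answer is not monotone in the regularity of the boundary. We begin with smooth domains. For a small $h\in C^\infty(M)$ let $F_h(x):=x+h(x)\nu(x)$, and let $\Omega_h$ be the domain bounded by $F_h(M)$.

\begin{prop}[Prescribing a finite sum]\label{prop:flex}
Let $M$ be smooth, let $K\subsetneq M$ be compact, let $O\supset K$ be open and let $\psi\in C^\infty(M)$. For all $l\in\N$ and $\epsilon>0$ there exist $h\in C_0^\infty(O)$ with $\|h\|_{C^l}<\epsilon$ and a nontrivial finite sum $u$ of Steklov eigenfunctions of $\Omega_h$ such that
\[
u\circ F_h=\psi\quad\mbox{on }K.
\]
If $\psi>0$ on the closure of $M\setminus K$, one can also achieve $u\circ F_h>0$ there.
\end{prop}

The choice $\psi=0$ disproves \eqref{eq:SI}, even for smooth, strictly convex domains which agree with a ball outside a small cap. There is no weaker universal rate either, and no restriction on the nodal sets of sums.

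\begin{cor}[Nodal sets and generic failure]\label{cor:generic}
Let $M$ be smooth.
\begin{itemize}
\item[(a)] For every closed $Z\subsetneq M$ there are arbitrarily $C^\infty$-small $h$ for which $F_h(Z)$ is exactly the zero set of a finite sum of Steklov eigenfunctions of $\Omega_h$.
\item[(b)] Let $\Theta:[1,\infty)\to(0,\infty)$ be arbitrary. For all $h$ in a residual subset of a neighbourhood of $0$ in $C^\infty(M)$, and all open $\omega$ with $\overline\omega\neq M$,
\[
\limsup_{\lambda\to\infty}\frac{\mathcal C_{\Omega_h}(\lambda,F_h(\omega))}{\Theta(\lambda)}=\infty.
\]
\end{itemize}
\end{cor}

Our second main result states that a definite lack of smoothness restores the inequality. Throughout, $k\geq2$ is an integer and $\alpha\in(0,1)$.

\begin{defi}
Let $M$ be of class $C^{k,\alpha}$. Suppose that $\Gamma\subset M$ is, in suitable Cartesian coordinates, the graph of a function $\gamma\in C^{k,\alpha}(\overline B)$ over a ball $B\subset\R^n$. We call $\Gamma$ rough if there are $c>0$ and $\beta<k+1+\alpha$ such that
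\begin{equation}\label{eq:rough}
\sup_{B_s(y)}|\gamma-P|\geq cs^\beta
\end{equation}
for all sufficiently small balls $B_s(y)\subset B$ and all polynomials $P$ of degree at most $k+1$.
\end{defi}

\begin{prop}[Spectral inequality on rough boundaries]\label{prop:rough}
Let $M$ be of class $C^{k,\alpha}$ and assume that $\omega$ contains a rough piece. Then \eqref{eq:SI} holds. Moreover, for every $T>0$ there are $C>0$ and $\theta\in(0,1)$ such that for all $f\in L^2(M)$
\begin{equation}\label{eq:onetime}
\|e^{-T\Lambda}f\|_{L^2(M)}\leq C\|e^{-T\Lambda}f\|_{L^2(\omega)}^{\theta}\|f\|_{L^2(M)}^{1-\theta}.
\end{equation}
\end{prop}

Roughness is typical in the sense of measure. Let a part of an arbitrary $C^{k,\alpha}$ boundary be the graph of $\gamma$ over a neighbourhood of $\overline B$. Let $\zeta$ be a small smooth cut-off function in this neighbourhood which equals a positive constant on $B$. We replace $\gamma$ by
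\begin{equation}\label{eq:random}
\gamma_\xi(x'):=\gamma(x')+\zeta(x')\sum_{j\geq1}\xi_j2^{-j(k+1)}\cos(2^jx_1),
\end{equation}
where the $\xi_j$ are independent and uniformly distributed in $[-1,1]$. The series converges in $C^{k,\alpha}$.

\begin{cor}[Random boundaries]\label{cor:random}
Almost surely, the domain defined by \eqref{eq:random} satisfies \eqref{eq:SI} and \eqref{eq:onetime} for every open $\omega$ which meets the graph over $B$.
\end{cor}

The next statement locates the obstruction: a counterexample has to be analytic on a dense part of $\omega$, but it cannot be quasi-analytic globally. Denjoy--Carleman classes are recalled in Section \ref{sec:not}.

\begin{prop}[Regularity and unique continuation]\label{prop:reg}
\mbox{}
\begin{itemize}
\item[(a)] Let $M$ be of class $C^{2,\alpha}$. If some $u\in E_\lambda\setminus\{0\}$ vanishes on an open set $\omega$, then $M$ is real analytic on a dense open subset of $\omega$.
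\item[(b)] Let $\E$ be a Denjoy--Carleman class. Then $\mathcal C_\Omega(\lambda,\omega)<\infty$ for all domains with connected boundary of class $\E$, all $\lambda$ and all open $\omega\neq\emptyset$ if and only if $\E$ is quasi-analytic.
\end{itemize}
\end{prop}

In particular there are counterexamples in every Gevrey class of order larger than one. Finally, the failure is a general consequence of nonlocality.

\begin{prop}[General nonlocal operators]\label{prop:pdo}
Let $P\geq0$ be a self-adjoint elliptic pseudodifferential operator of order $\mu>0$ on a closed Riemannian manifold $(M,g)$, mapping real functions to real functions. Let $K\neq\emptyset$ be compact. Assume that there is a real $\chi\in C^\infty(M)$ with $\chi=0$ and $P\chi\neq0$ at every point of $K$. Then there are smooth densities $\rho$, arbitrarily $C^\infty$-close to $1$, for which a nontrivial finite sum of eigenfunctions of $P\varphi=\sigma\rho\varphi$ vanishes on $K$.
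\end{prop}

By Peetre's theorem \cite{Pee}, there is such a set $K$ with nonempty interior unless $P$ is a differential operator. For $P=(-\Delta_g)^s$, $s\in(0,1)$, on a connected manifold, every compact $K\neq M$ is admissible. Indeed, the heat semigroup formula shows that $P\chi<0$ outside the support of any nontrivial $\chi\geq0$. For $\rho=1$ this operator has the eigenfunctions of the Laplacian, so its spectral inequality holds but is unstable.

We now describe the arguments. The proof of Proposition \ref{prop:rough} starts from the scheme used for single eigenfunctions in \cite{BL} and \cite[Section 5]{Ru}: a bulk lower bound is transferred to the boundary by the stability of the Cauchy problem. This shows that $u$ and $\Lambda u$ cannot both be very small on $\omega$. It remains to exclude that $u$ alone is small. In that case $U$ nearly solves a free boundary problem whose Neumann datum $\Lambda u$ is as regular as $M$ itself. We deduce that $M$ nearly gains a derivative on an exponentially small ball, contrary to \eqref{eq:rough}. The qualitative principle that an exceptional solution forces a regular boundary is known from the Pompeiu problem \cite{Wil} and from scattering theory \cite{CV}, \cite{SS}.

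For Proposition \ref{prop:flex} we start from a fixed smooth function $\chi$. Its spectral tail above $\lambda$ has size $O(\lambda^{-\infty})$. We remove this tail exactly, by moving the boundary near $K$ and by changing $\chi$ away from $K$. All losses in the resulting fixed point problem are polynomial in $\lambda$.

The article is organized as follows. Section 2 contains the lower bounds for the Cauchy data, and Section 3 applies them to rough boundaries. In Section 4 we prove an abstract perturbation lemma, from which the counterexamples are derived in Section 5. Section 6 treats Proposition \ref{prop:reg}. Two standard regularity facts are proved in the appendix.

\subsection{Motivation}
\subsubsection{The Stadium}
A simple example displays the role of piecewise analyticity. Let $\Omega$ consist of the points at distance less than one from a closed ball in $\R^n\times\{0\}$. On its boundary $\nu_{n+1}=x_{n+1}$, so that $x_{n+1}$ is a Steklov eigenfunction with eigenvalue one. Hence $1-x_{n+1}\in E_1$ vanishes on the upper flat face. This boundary is only of class $C^{1,1}$. Proposition \ref{prop:flex} shows that neither its singularities nor its symmetry are responsible for the phenomenon.

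\subsubsection{Heuristics for the Role of Nonlocality}
Suppose that $\chi$ vanishes near $K$. If the boundary is displaced there by $h\nu$, the trace of the harmonic extension of $\chi$ changes by about $h\Lambda\chi$. For a local operator the analogous term would vanish. For $\Lambda$, Hopf's lemma gives $\Lambda\chi<0$ near $K$ as soon as $\chi\geq0$ is nontrivial. Thus any small correction of the trace on $K$ can be produced by a suitable $h$.

\subsection{Notation}\label{sec:not}
\begin{itemize}
\item Functions are real valued, except where we speak of holomorphic maps between function spaces. We write $x=(x',x_{n+1})$, and $\nabla_T$ for the tangential gradient. The symbol $O(\lambda^{-\infty})$ means $O(\lambda^{-j})$ for every $j$.
\item If $M$ is of class $C^{k,\alpha}$, $\|u\|_{L^2(M)}=1$ and $u,\Lambda u\in C^{k,\alpha}(M)$, we set
\begin{equation}\label{eq:L}
N:=\int_\Omega|\nabla U|^2=(\Lambda u,u)_{L^2(M)},\qquad
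L:=e^{N}\big(2+\|u\|_{C^{k,\alpha}}+\|\Lambda u\|_{C^{k,\alpha}}\big).
\end{equation}
Constants never depend on $u$. As $L\geq2$, they can be absorbed into powers of $L$.
\item A Denjoy--Carleman class $\E$ is given by a log-convex sequence $1=\mathfrak m_0\leq\mathfrak m_1\leq\dots$ with $\mathfrak m_{j+1}\leq C^{j+1}\mathfrak m_j$. It consists of the maps which locally satisfy $|D^jg|\leq C^{j+1}j!\,\mathfrak m_j$. It contains the analytic maps and is stable under products, derivatives, composition and inversion, see \cite{RS}. It is quasi-analytic if its germs are determined by their Taylor series. Otherwise it contains cut-off functions.
\end{itemize}

\section{Lower Bounds in the Bulk and for the Cauchy Data}

In this and the next section $M$ is of class $C^{k,\alpha}$ and $u$ is as in \eqref{eq:L}. For smooth boundaries a sharp form of the following lemma is due to Wang and Zhang \cite[Theorem 1]{WZ}. We include the frequency function argument, as we need it in finite regularity.

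\begin{lem}[Bulk lower bound]\label{lem:bulk}
There are an open set $G\Subset\Omega$ and $C>0$ such that $\|U\|_{L^2(G)}\geq e^{-C(N+1)}$.
\end{lem}

\begin{proof}
Let $d$ be the distance to $M$. Choose $\delta>0$ and a vector field $X\in C^1(\overline\Omega)$ such that $d$ is $C^2$ and $X=-\nabla d$ on $\{d\leq\delta\}$. For $0\leq t\leq\delta$ put
\[
H(t):=\int_{\{d=t\}}U^2,\qquad D(t):=\int_{\{d>t\}}|\nabla U|^2=\int_{\{d=t\}}U\,X\cdot\nabla U.
\]
By the maximum principle and interior analyticity, $H>0$. Since $H(t)=\int_{\{d>t\}}\dv(U^2X)$, we have $H'=-2D+O(H)$. Next we integrate Rellich's identity
\[
\dv\big(|\nabla U|^2X-2(X\cdot\nabla U)\nabla U\big)=|\nabla U|^2\dv X-2\nabla U\cdot DX\,\nabla U
\]
over $\{d>t\}$ and obtain
\[
D'=-\int_{\{d=t\}}|\nabla U|^2=-2\int_{\{d=t\}}(X\cdot\nabla U)^2+O(D)\leq-\frac{2D^2}{H}+CD.
\]
Thus $(D/H)'\leq CD/H$, and so $D/H\leq CN$ on $[0,\delta]$. It follows that $(\log H)'\geq-C(N+1)$. As $H(0)=1$, the claim holds with $G=\{d>\delta/2\}$.
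\end{proof}

\begin{lem}[Lower bound for the Cauchy data]\label{lem:cauchy}
For every open $\emptyset\neq\Sigma\subset M$ there is $C>0$ such that $\sup_\Sigma(|U|+|\nabla U|)\geq L^{-C}$.
\end{lem}

\begin{proof}
We may assume that $\Sigma$ is a small coordinate ball. The interior stability estimate for the Cauchy problem \cite[Theorem 1.7]{ARRV} provides $C>0$ and $\theta\in(0,1)$ such that every harmonic $U\in H^1(\Omega)$ satisfies
\[
\|U\|_{L^2(G)}\leq C\tau^\theta\big(\|U\|_{L^2(\Omega)}+\tau\big)^{1-\theta},\qquad
\tau:=\|U\|_{H^{1/2}(\Sigma)}+\|\p_\nu U\|_{H^{-1/2}(\Sigma)}.
\]
Schauder's estimate for the Dirichlet problem gives
\begin{equation}\label{eq:UL}
\|U\|_{C^{k,\alpha}(\overline\Omega)}\leq CL.
\end{equation}
Since $\tau\leq C\sup_\Sigma(|U|+|\nabla U|)$, Lemma \ref{lem:bulk} concludes the proof.
\end{proof}

\begin{rmk}
For $u\in E_\lambda$ we have $N\leq\lambda$, $\Lambda u\in E_\lambda$ and $\|\Lambda u\|_{L^2}\leq\lambda$. Hence Lemma \ref{lem:bern} yields
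\begin{equation}\label{eq:Llambda}
L\leq e^{C\lambda}.
\end{equation}
By interpolation, Lemma \ref{lem:cauchy} therefore implies
\[
\|u\|_{L^2(M)}\leq e^{C\lambda}\big(\|u\|_{L^2(\omega)}+\|\Lambda u\|_{L^2(\omega)}\big),\qquad u\in E_\lambda,
\]
on every $C^{2,\alpha}$ boundary. The whole issue in \eqref{eq:SI} is the removal of the last term.
\end{rmk}

\section{Consequences for Rough Boundaries}

\subsection{Removing the Neumann Data}

\begin{prop}\label{prop:key}
If $\Gamma\subset M$ is rough, there is $C>0$ such that $\|u\|_{L^2(\Gamma)}\geq L^{-C}$ for all $u$ as in \eqref{eq:L}.
\end{prop}

We work with quotients of derivatives of $U$, a device familiar from the higher regularity of free boundaries, see e.g. \cite{DS}. They solve a linear problem, which makes it easy to keep track of the error caused by $u\not\equiv0$ on $\Gamma$.

\begin{proof}
Let $\Omega$ lie above the graph $\Gamma$ of $\gamma$. For $x'\in B$ let $\tilde u(x')$ and $\tilde v(x')$ be the values of $u$ and $\Lambda u$ at $(x',\gamma(x'))$, and put $\varepsilon:=\|\tilde u\|_{C^1(B)}\leq CL$. Interpolation gives $\varepsilon\leq C\|u\|_{L^2(\Gamma)}^\theta L^{1-\theta}$ for some $\theta\in(0,1)$. Hence it suffices to prove $\varepsilon\geq L^{-C}$. Subscripts on $U$, $\tilde u$, $\tilde v$ and $\gamma$ denote partial derivatives.

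\emph{Step 1: A nondegenerate point.}
On $\Gamma$ we have
\begin{equation}\label{eq:tang}
\tilde u_i=U_i+\gamma_iU_{n+1},\qquad i=1,\dots,n,
\end{equation}
and therefore $|U|+|\nabla U|\leq C(\varepsilon+|U_{n+1}|)$. We apply Lemma \ref{lem:cauchy} on the graph over the concentric ball $\frac12B$. Either $\varepsilon\geq L^{-C}$ and we are done, or there is $p=(y,\gamma(y))$ with $y\in\frac12B$ and $|U_{n+1}(p)|\geq L^{-C_1}$.

Let $r:=L^{-C_2}$ and $q:=U_{n+1}/U_{n+1}(p)$. On the unit half ball $B_1^+\subset\R^{n+1}$ we use the coordinates
\[
x(z):=\big(y+rz',\ \gamma(y+rz')+rz_{n+1}\big).
\]
By \eqref{eq:UL} and $k\geq2$, we can fix $C_2$ so large that $B_r(y)\subset B$, $x(B_1^+)\subset\Omega$ and
\begin{equation}\label{eq:q}
\|q\circ x-1\|_{C^{k-1,\alpha}(B_1^+)}\leq\tfrac12.
\end{equation}

\emph{Step 2: A linear problem for the slope.}
Fix $i\leq n$ and set $w:=U_i/U_{n+1}$ on $x(B_1^+)$. This function is $C^1$ up to $\Gamma$ and bounded by $L^C$. As $U_i$ and $U_{n+1}$ are harmonic, $\dv(q^2\nabla w)=0$. By \eqref{eq:tang},
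\begin{equation}\label{eq:slope}
w=-\gamma_i+O(L^C\varepsilon)\quad\mbox{on }\Gamma.
\end{equation}
To compute the normal derivative, let $T_i:=e_i+\gamma_ie_{n+1}$. Using \eqref{eq:tang} again,
\[
U_{n+1}^2\,\p_\nu w=\nu\cdot D^2U\,(U_{n+1}e_i-U_ie_{n+1})
=U_{n+1}\,\nu\cdot D^2U\,T_i-\tilde u_i\,\nu\cdot D^2U\,e_{n+1}.
\]
Differentiating $\tilde v=\nu\cdot\nabla U$ along $\Gamma$ gives $\nu\cdot D^2U\,T_i=\tilde v_i-\p_i\nu\cdot\nabla U$. The vector $\p_i\nu$ is tangential, so the last term is $O(\varepsilon)$. We arrive at
\begin{equation}\label{eq:neu}
\p_\nu w=\frac{\tilde v_i}{U_{n+1}}+O(L^C\varepsilon).
\end{equation}
Because $L$ controls $\Lambda u$ in $C^{k,\alpha}$, the first term on the right is bounded by $L^C$ in $C^{k-1,\alpha}$. This is one derivative more than \eqref{eq:UL} gives for the left hand side.

\emph{Step 3: Gaining a derivative up to a small error.}
In the variable $z$ the equation reads $\dv(a\nabla w)=0$ in $B_1^+$. By \eqref{eq:q}, the symmetric matrix $a$ is elliptic and bounded in $C^{k-1,\alpha}$, uniformly in $u$. The conormal derivative on the flat boundary equals $rq^2(1+|\nabla\gamma|^2)^{1/2}\p_\nu w$. By \eqref{eq:neu} it has the form $g_1+g_2$ with
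\[
\|g_1\|_{C^{k-1,\alpha}}\leq L^C,\qquad\|g_2\|_{L^\infty}\leq L^C\varepsilon.
\]
Let $w^{(2)}\in H^1(B_1^+)$ solve the same equation, with conormal derivative $g_2$ on the flat boundary and zero trace on the spherical boundary. Put $w^{(1)}:=w-w^{(2)}$. The energy estimate and the local boundedness estimate for the conormal problem (see \cite{Lie}) give
\[
\|w^{(2)}\|_{L^2(B_1^+)}+\|w^{(2)}\|_{L^\infty(B_{1/2}^+)}\leq C\|g_2\|_{L^\infty}\leq L^C\varepsilon.
\]
The local Schauder estimate gives
\[
\|w^{(1)}\|_{C^{k,\alpha}(B_{1/2}^+)}\leq C\big(\|w^{(1)}\|_{L^2(B_1^+)}+\|g_1\|_{C^{k-1,\alpha}}\big)\leq L^C.
\]

\emph{Step 4: Conclusion.}
We undo the scaling, which costs a power of $L$, and expand $w^{(1)}$ at $y$ for each $i$. By \eqref{eq:slope}, there is an $\R^n$-valued polynomial $R$ of degree at most $k$ with
\[
|\nabla\gamma-R|\leq L^C(s^{k+\alpha}+\varepsilon)\quad\mbox{on }B_s(y),\qquad s\leq r/2.
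\]
The polynomial $P(x'):=\gamma(y)+\int_0^1R(y+t(x'-y))\cdot(x'-y)\,dt$ has degree at most $k+1$. For small $s\leq r/2$, condition \eqref{eq:rough} thus implies
\[
cs^\beta\leq\sup_{B_s(y)}|\gamma-P|\leq L^{C_3}(s^{k+1+\alpha}+\varepsilon).
\]
As $\beta<k+1+\alpha$, we may take $s=L^{-C_4}$ with $C_4$ so large that $s$ is admissible and $L^{C_3}s^{k+1+\alpha}\leq\frac c2s^\beta$. This leaves $\varepsilon\geq L^{-C}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rough}]
Inequality \eqref{eq:SI} follows from Proposition \ref{prop:key} and \eqref{eq:Llambda}.

For \eqref{eq:onetime} let $u=e^{-T\Lambda}f$, normalized by $\|u\|_{L^2}=1$, so that $\|f\|_{L^2}\geq1$. The function $t\mapsto\log\|e^{-t\Lambda}f\|_{L^2}$ is convex, and at $t=T$ it has value $0$ and derivative $-N$. Hence $TN\leq\log\|f\|_{L^2}$. Summing Lemma \ref{lem:bern} over dyadic spectral intervals gives $\|u\|_{C^{k,\alpha}}+\|\Lambda u\|_{C^{k,\alpha}}\leq C_T\|f\|_{L^2}$. Therefore $L\leq C_T\|f\|_{L^2}^{1+1/T}$. Proposition \ref{prop:key} yields $1\leq C_T\|u\|_{L^2(\omega)}\|f\|_{L^2}^{C'}$ with $C'=C'(T)$. This is \eqref{eq:onetime} with $\theta=1/(1+C')$.
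\end{proof}

\subsection{Random Boundaries}

\begin{proof}[Proof of Corollary \ref{cor:random}]
Roughness passes to smaller balls, so it suffices to prove that $\gamma_\xi$ almost surely satisfies \eqref{eq:rough} on $B$. Fix $\beta\in(k+1,k+1+\alpha)$. Choose $\delta>0$ with $\delta':=\beta-(1+\delta)(k+1)>0$, an integer $J>n/\delta'$, and $\vartheta\in C_0^\infty(B_1)$ with $\int\vartheta=2$.

Let $r=2^{-l}$ and let $y\in r\mathbb Z^n$ satisfy $B_r(y)\subset B$. Let $I$ consist of the first $J$ integers $j\geq(1+\delta)l$, and define
\[
\ell_j(g):=\int g(y+rz)\cos\big(2^j(y_1+rz_1)\big)\vartheta(z)\,dz,\qquad j\in I.
\]
As $2^jr\geq r^{-\delta}$, integration by parts gives $\ell_j(\cos(2^ix_1))=\delta_{ij}+O(r^\infty)$ for $i,j\in I$. We condition on all $\xi_i$ with $i\notin I$. For large $l$, the vector $(\ell_j(\gamma_\xi))_{j\in I}$ is then an affine function of $(\xi_j)_{j\in I}$ with determinant at least $cr^{J(1+\delta)(k+1)}$. Consequently
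\[
\mathbb P\Big(\max_{j\in I}|\ell_j(\gamma_\xi)|\leq r^\beta\Big)\leq Cr^{J\delta'}.
\]
There are $O(r^{-n})$ centres $y$. By the Borel--Cantelli lemma, almost surely none of these events occurs for large $l$.

Now let $P$ have degree at most $k+1$, with $\sup_{B_r(y)}|\gamma_\xi-P|\leq1$. Then $P(y+r\,\cdot)$ has bounded coefficients, so $\ell_j(P)=O(r^\infty)$. Hence, for large $l$,
\[
r^\beta\leq C\sup_{B_r(y)}|\gamma_\xi-P|+O(r^\infty).
\]
Every small ball in $B$ contains one of the balls $B_r(y)$ with comparable radius, and \eqref{eq:rough} follows.
\end{proof}

\section{Removing a Spectral Tail}

\subsection{A Perturbation Lemma}
Let $A\geq0$ be a self-adjoint elliptic pseudodifferential operator of order $\mu>0$ on a closed $n$-dimensional Riemannian manifold $M$, preserving real functions. Let $\varphi_j$ be an orthonormal basis of eigenfunctions with eigenvalues $\sigma_j$. We use the Sobolev norms $\|f\|_r:=\|(1+A)^{r/\mu}f\|_{L^2}$ and fix an integer $m>n/2+\mu+2$.

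Let $f\mapsto A[f]\in\mathcal L(H^m,H^{m-\mu})$ be bounded and holomorphic near $0\in H^m$, with $A[0]=A$. Assume that $A[f]$ preserves real functions if $f$ is real. We write $\dot A[f]$ for the derivative at $0$ in the direction $f$, and
\begin{equation}\label{eq:riesz}
\Pi[f]:=\frac1{2\pi i}\oint_{|z|=\lambda}(z-A[f])^{-1}dz
\end{equation}
whenever the resolvent exists on the circle. This projection has finite rank. If $A[f]$ is symmetric with respect to some positive density, its range is spanned by eigenfunctions of $A[f]$.

\begin{lem}\label{lem:pert}
Let $\chi,\eta\in C^\infty(M)$ be real. Assume that
\begin{equation}\label{eq:hyp}
\begin{split}
&\dot A[f]\chi=A(\eta f)+R_1f+R_2f,\\
&\|R_1f\|_{m-\mu}\leq\tfrac18\|f\|_m,\qquad\|R_2f\|_{m-\mu+1}\leq C\|f\|_m.
\end{split}
\end{equation}
Then, along a sequence $\lambda\to\infty$, the map
\begin{equation}\label{eq:G}
\G(f):=\chi+(1-\eta)f-\Pi[f](\chi-\eta f)
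\end{equation}
has real zeros $f_\lambda$ with $\|f_\lambda\|_m=O(\lambda^{-\infty})$, at which $D\G$ is invertible on $H^m$. In particular, $\chi+(1-\eta)f_\lambda$ lies in the range of $\Pi[f_\lambda]$.
\end{lem}

\begin{proof}
\emph{Step 1: Polynomial bounds.}
Let $p:=n/\mu$. There are $O(\tau^p)$ eigenvalues below $2\tau$. Hence every interval $[\tau,2\tau]$, $\tau\geq1$, contains a point $\lambda$ at distance at least $c\lambda^{1-p}$ from the spectrum. We only consider such $\lambda$. For $|z|=\lambda$,
\[
\|(z-A)^{-1}\|_{H^{m-\mu}\to H^m}=\sup_j\frac{1+\sigma_j}{|z-\sigma_j|}\leq C\lambda^p.
\]
By a Neumann series, $\Pi[f]$ is defined and holomorphic for $\|f\|_m<c\lambda^{-p}$, with norm $O(\lambda^{p+1})$ on $H^m$. By Cauchy's estimates its first two derivatives are $O(\lambda^{3p+1})$ on the ball of half this radius.

\emph{Step 2: The derivative of the projection.}
Let $Q:=1-\Pi[0]$. Inverses followed by $Q$ are taken on the range of $Q$. We claim that
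\begin{equation}\label{eq:dPi}
\big\|\dot\Pi[f]\chi+A^{-1}Q\dot A[f]\chi\big\|_m\leq C\lambda^{-1}\|f\|_m.
\end{equation}
Write $\chi=\sum c_j\varphi_j$, where the $c_j$ decay rapidly. The part of $\chi$ with $\sigma_j>\lambda/2$ is $O(\lambda^{-\infty})$ in $H^m$. By Step 1 its contribution to \eqref{eq:dPi} is negligible. For $\sigma_j\leq\lambda/2$, differentiating \eqref{eq:riesz} and taking residues gives
\[
\dot\Pi[f]\varphi_j=-(A-\sigma_j)^{-1}Q\dot A[f]\varphi_j.
\]
For $\sigma>\lambda$ we have
\[
(1+\sigma)\Big|\frac1{\sigma-\sigma_j}-\frac1\sigma\Big|\leq\frac{4\sigma_j}\lambda.
\]
Thus these modes contribute at most $C\lambda^{-1}\|f\|_m\sum_j|c_j|\sigma_j(1+\sigma_j)^{m/\mu}$. The sum converges, which proves \eqref{eq:dPi}.

The operator $A^{-1}Q$ has norm at most $2$ from $H^{m-\mu}$ to $H^m$, and at most $2\lambda^{-1/\mu}$ from $H^{m-\mu+1}$ to $H^m$. Inserting \eqref{eq:hyp} into \eqref{eq:dPi} therefore yields
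\begin{equation}\label{eq:dPi2}
\big\|\dot\Pi[f]\chi+Q(\eta f)\big\|_m\leq\big(\tfrac14+o(1)\big)\|f\|_m\quad\mbox{as }\lambda\to\infty.
\end{equation}

\emph{Step 3: The fixed point.}
We have $\G(0)=Q\chi=O(\lambda^{-\infty})$ and
\[
D\G(0)f=f-Q(\eta f)-\dot\Pi[f]\chi.
\]
By \eqref{eq:dPi2}, $\|D\G(0)-1\|\leq\frac14+o(1)$. By Step 1, $\|D^2\G\|\leq C\lambda^{3p+1}$. For large $\lambda$ it follows that $\|D\G-1\|\leq\frac12$ on the ball $\|f\|_m\leq\lambda^{-3p-2}$, and that $\|\G(0)\|_m\leq\frac12\lambda^{-3p-2}$. Hence $f\mapsto f-\G(f)$ is a contraction of the real part of this ball into itself. Its fixed point satisfies $\|f_\lambda\|_m\leq2\|Q\chi\|_m$.
\end{proof}

\subsection{Regularity by Reparametrization}
Lemma \ref{lem:pert} only produces $H^m$ solutions. We upgrade them by the parameter trick of Angenent \cite{Ang}. Let $\E$ be either $C^\infty$ or a Denjoy--Carleman class, and let $M\subset\R^D$ be a closed submanifold of class $\E$. The nearest point projection $\pi$ onto $M$ is of class $\E$. For small $t\in\R^D$,
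\[
\Phi_t(x):=\pi(x+t)
\]
is a diffeomorphism of $M$. By density, $g\circ\Phi_t\to g$ in $H^m$ as $t\to0$ for each $g\in H^m$.

\begin{lem}\label{lem:param}
\mbox{}
\begin{itemize}
\item[(a)] If $g\in\E(M)$, then $t\mapsto g\circ\Phi_t$ is of class $\E$ with values in $H^m$.
\item[(b)] Let $t\mapsto\dd_t$ be of class $\E$ with values in a Banach space, and let $S$ be holomorphic near $\dd_0$ with values in $C^0(M)$. If $g\circ\Phi_t=S(\dd_t)$ for small $t$, then $g\in\E(M)$.
\end{itemize}
\end{lem}

\begin{proof}
The $H^m$ norm of a $j$-th derivative in $t$ is bounded by derivatives of $g\circ\pi$ of order at most $j+m$. Together with $\mathfrak m_{j+1}\leq C^{j+1}\mathfrak m_j$ this gives (a). In (b), the map $t\mapsto S(\dd_t)$ is of class $\E$ by Fa\`a di Bruno's formula, Cauchy's estimates and $\mathfrak m_i\mathfrak m_j\leq\mathfrak m_{i+j}$. Evaluating at $x\in M$, we see that $t\mapsto g(\pi(x+t))$ is of class $\E$.
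\end{proof}

\section{Consequences of the Perturbation Lemma: Counterexamples}

\subsection{The Steklov Problem}
Let $\iota:M\to\R^{n+1}$ be the inclusion. For a real $F$ close to $\iota$ in $H^m$, let $\Lambda_F$ be the Dirichlet-to-Neumann map of the domain bounded by $F(M)$, pulled back to $M$ by $F$. It is symmetric with respect to the pulled back surface measure. By Lemma \ref{lem:hol} it extends holomorphically in $F$. Let $\Pi_F$ be its projection \eqref{eq:riesz}. As $F$ and $F\circ\Phi_t$ have the same image,
\begin{equation}\label{eq:equiv}
\Lambda_{F\circ\Phi_t}(g\circ\Phi_t)=(\Lambda_Fg)\circ\Phi_t,\qquad
\Pi_{F\circ\Phi_t}(g\circ\Phi_t)=(\Pi_Fg)\circ\Phi_t.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:flex}]
We prove slightly more: if $\E$ is $C^\infty$ or a Denjoy--Carleman class which is not quasi-analytic, and if $M$ and $\psi$ are of class $\E$, then $h$ can be chosen of class $\E$. Fix $m>l+n/2+3$.

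\emph{Step 1: Choice of the data.}
Choose $\eta\in\E(M)$ with $\eta=1$ on $K$, $\supp\eta\subset O$ and $\supp\eta\neq M$. Choose a nontrivial $\chi_0\in\E(M)$ with $\chi_0\geq0$ which vanishes near $\supp\eta$. By Hopf's lemma, $\Lambda\chi_0<0$ near $\supp\eta$. By \eqref{eq:equiv} with $F=\iota$ and Lemma \ref{lem:param}, $\Lambda\chi_0\in\E(M)$. Hence $b:=-\eta/\Lambda\chi_0$, extended by zero, belongs to $\E(M)$. We set
\[
\chi:=\chi_0+\kappa\psi,\qquad Y:=b\nu,\qquad A[f]:=\Lambda_{\iota+fY},
\]
where $\kappa>0$ will be small.

\emph{Step 2: Construction in $H^m$.}
Let $W$ be the harmonic extension of $\chi$. We apply \eqref{eq:shape} with $h=bf$, and use that $b\Lambda\chi_0=-\eta$ and that $\nabla_T\chi_0=0$ on $\supp b$. This gives $\dot A[f]\chi=\Lambda(\eta f)+R_1f+R_2f$ with
\[
R_1f=-\kappa\big(\Lambda(bf\Lambda\psi)+\nabla_T(bf)\cdot\nabla_T\psi\big),\qquad R_2f=bf\,\nu\cdot D^2W\nu.
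\]
We fix $\kappa$ so small that $\chi\not\equiv0$ and that \eqref{eq:hyp} holds with $\mu=1$. Let $f=f_\lambda$ be given by Lemma \ref{lem:pert}, put $h:=bf$, and define $u$ by
\[
u\circ F_h:=\kappa^{-1}\big(\chi+(1-\eta)f\big).
\]
Then $u$ is a finite sum of Steklov eigenfunctions of $\Omega_h$. On $K$ we have $\eta=1$ and $\chi_0=0$, so $u\circ F_h=\psi$ there. Since $f_\lambda\to0$ in $C^l$, we can fix $\lambda$ so large that $\|h\|_{C^l}<\epsilon$ and $u\not\equiv0$. The positivity statement follows in the same way from $\chi\geq\kappa\psi$.

\emph{Step 3: Regularity.}
We keep $\lambda$ fixed and regard the data $\dd=(F_0,Y,\chi,\eta)\in H^m(M;\C^{2n+4})$ as variables in
\[
\G(g,\dd)=\chi+(1-\eta)g-\Pi_{F_0+gY}(\chi-\eta g).
\]
Let $\dd_0$ consist of $F_0=\iota$ and the data of Step 1. The map $\G$ is holomorphic near its zero $(f,\dd_0)$, and $D_g\G$ is invertible there. By the implicit function theorem, the zeros near $(f,\dd_0)$ form the graph $g=S(\dd)$ of a holomorphic map $S$.

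Let $\dd_t:=\dd_0\circ\Phi_t$. By \eqref{eq:equiv},
\[
\G(f\circ\Phi_t,\dd_t)=\G(f,\dd_0)\circ\Phi_t=0.
\]
As $(f\circ\Phi_t,\dd_t)\to(f,\dd_0)$, we conclude that $f\circ\Phi_t=S(\dd_t)$ for small $t$. Lemma \ref{lem:param} shows that $f$, and hence $h$, is of class $\E$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:generic}]
For (a), choose a smooth $\psi\geq0$ with zero set $Z$ and a compact neighbourhood $K\neq M$ of $Z$, and apply Proposition \ref{prop:flex}.

For (b), let $\mathcal U$ be a small open neighbourhood of $0$ in $C^\infty(M)$. This is a Baire space. Given a compact $K\subsetneq M$ and $i\in\N$, let $\mathcal U_{K,i}$ be the set of $h\in\mathcal U$ for which some $\lambda>i$ outside the Steklov spectrum of $\Omega_h$ satisfies
\[
\mathcal C_{\Omega_h}(\lambda,F_h(K))>i\,\Theta(\lambda).
\]
This set is open. Indeed, let $h_0\in\mathcal U_{K,i}$. By Lemma \ref{lem:hol}, applied to $\Omega_{h_0}$, the number $\lambda$ stays outside the spectrum for $h$ near $h_0$, and the pulled back projection onto $E_\lambda$ depends continuously on $h$. Thus a strict inequality $\|u\|_{L^2(\p\Omega_h)}>i\,\Theta(\lambda)\|u\|_{L^2(F_h(K))}$ persists.

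The set is also dense. Given $h_0\in\mathcal U$, we apply Proposition \ref{prop:flex} to $\Omega_{h_0}$, with $\psi=0$ and a proper compact neighbourhood of $F_{h_0}(K)$. A sufficiently small normal graph over $\p\Omega_{h_0}$ is of the form $\p\Omega_h$ with $h$ close to $h_0$, and the resulting sum vanishes on $F_h(K)$. Then $\mathcal C_{\Omega_h}(\lambda,F_h(K))=\infty$ for all large $\lambda$.

Finally, we intersect the sets $\mathcal U_{K,i}$ over $i\in\N$ and over the complements $K$ of the nonempty members of a countable base of $M$. Each $\omega$ with $\overline\omega\neq M$ lies in one of these $K$, which proves (b).
\end{proof}

\subsection{General Nonlocal Operators}

\begin{proof}[Proof of Proposition \ref{prop:pdo}]
Choose smooth functions $\eta,\tilde\eta$ supported in $\{P\chi\neq0\}$, with $\eta=1$ on $K$ and $\tilde\eta=1$ near $\supp\eta$. Put $b:=\tilde\eta/P\chi$ and, for arbitrarily large $m$,
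\[
A[f]:=e^{bP(\eta f)}P.
\]
This family is holomorphic because $H^{m-\mu}$ is an algebra. Moreover,
\[
\dot A[f]\chi=\tilde\eta P(\eta f)=P(\eta f)-(1-\tilde\eta)P(\eta f).
\]
The last term is a smoothing operator applied to $f$, so \eqref{eq:hyp} holds with $R_1=0$. Let $f=f_\lambda$ be given by Lemma \ref{lem:pert} and set $\rho:=e^{-bP(\eta f)}$. Then $A[f]=\rho^{-1}P$ is symmetric with respect to the density $\rho$. Thus $\chi+(1-\eta)f$ is a finite sum of eigenfunctions which vanishes on $K$. For large $\lambda$ it is nontrivial and $\rho-1$ is small in $H^{m-\mu}$.

To see that $f$ is smooth, we embed $M$ into some $\R^D$ and repeat Step 3 above with the data
\[
\dd_t:=(P_t,\ b\circ\Phi_t,\ \chi\circ\Phi_t,\ \eta\circ\Phi_t),\qquad P_t(g\circ\Phi_t):=(Pg)\circ\Phi_t.
\]
The curve $t\mapsto P_t$ is smooth in $\mathcal L(H^m,H^{m-\mu})$. Indeed, its derivatives are conjugates of sums of iterated commutators of $P$ with smooth vector fields, and these have order $\mu$ locally uniformly in $t$. The map \eqref{eq:G} is holomorphic in $f$ and the data, and it commutes with reparametrization. Hence $f\circ\Phi_t=S(\dd_t)$ as before, and Lemma \ref{lem:param} applies.
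\end{proof}

\section{Analyticity and Quasi-Analyticity}

\begin{proof}[Proof of Proposition \ref{prop:reg}]
\emph{Step 1: Proof of (a).}
By uniqueness in the Cauchy problem, $\Lambda u\neq0$ on a dense open subset of $\omega$. Let $p$ belong to this subset. We show that $M$ is analytic near $p$ by the hodograph method of Kinderlehrer, Nirenberg and Spruck \cite{KNS}.

Write $U=\sum_{j=1}^JU^j$, where the $U^j\in C^{2,\alpha}(\overline\Omega)$ are harmonic and $\p_\nu U^j=\sigma_jU^j$. After a rigid motion and a change of sign, $p=0$, $\nu(p)=-e_{n+1}$ and $a:=\p_{n+1}U(p)>0$. Then $z=(x',U(x))$ maps a neighbourhood of $p$ in $\overline\Omega$ diffeomorphically onto a half ball in $\{z_{n+1}\geq0\}$. Let $x_{n+1}=\Psi(z)$ be the inverse and $V^j(z):=U^j(x)$. In these coordinates the gradient and the normal are
\[
\mathcal D=\Big(\nabla'-\frac{\nabla'\Psi}{\p_{n+1}\Psi}\p_{n+1},\ \frac1{\p_{n+1}\Psi}\p_{n+1}\Big),\qquad
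\nu=\frac{(\nabla'\Psi,-1)}{\sqrt{1+|\nabla'\Psi|^2}}.
\]
The $C^{2,\alpha}$ functions $\Psi,V^1,\dots,V^J$ solve the analytic system
\begin{align*}
&\mathcal D\cdot\mathcal Dz_{n+1}=0,&&\mathcal D\cdot\mathcal DV^j=0&&\mbox{in }\{z_{n+1}>0\},\\
&-\frac{\sqrt{1+|\nabla'\Psi|^2}}{\p_{n+1}\Psi}=\sum_j\sigma_jV^j,&&\nu\cdot\mathcal DV^j=\sigma_jV^j&&\mbox{on }\{z_{n+1}=0\}.
\end{align*}
At the origin $\nabla'\Psi=0$. There, up to nonzero factors, the principal part of the linearized first column is
\[
(\Delta'+a^2\p_{n+1}^2)\dot\Psi=0,\qquad\p_{n+1}\dot\Psi=0,
\]
and it does not involve the $\dot V^j$. The principal part of the second column is the same Neumann problem for $\dot V^j$, plus terms in $\dot\Psi$. The system is thus triangular with Neumann problems on the diagonal. In particular, it is elliptic and satisfies the complementing condition.

By Morrey's theorem \cite[Section 6.8]{Mor}, a $C^{2,\alpha}$ solution of an analytic second order elliptic system with analytic complementing first order boundary conditions is analytic up to a flat boundary. Hence $M$, which near $p$ is the graph of $\Psi(\cdot,0)$, is analytic there.

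\emph{Step 2: Proof of (b).}
If $\E$ is not quasi-analytic, the proof of Proposition \ref{prop:flex}, applied to a ball and $\psi=0$, gives a counterexample of class $\E$.

Conversely, let $M$ be of a quasi-analytic class $\E$. Enlarging $\lambda$, we may assume that it is not an eigenvalue. For every polynomial $g$ on $\R^{n+1}$, identity \eqref{eq:equiv} reads
\[
(\Pi_\iota g)\circ\Phi_t=\Pi_{\iota\circ\Phi_t}(g\circ\Phi_t).
\]
By Lemma \ref{lem:param}, $\Pi_\iota g\in\E(M)$. Polynomials are dense in $L^2(M)$, and $\Pi_\iota$ is the orthogonal projection onto the finite dimensional space $E_\lambda$. Hence $E_\lambda\subset\E(M)$. As $M$ is connected, no nontrivial element of $E_\lambda$ vanishes on $\omega$, and so $\mathcal C_\Omega(\lambda,\omega)<\infty$.
\end{proof}

\section{Appendix}
We supply proofs of the two standard facts used above.

\subsection{Regularity of Finite Sums}

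\begin{lem}\label{lem:bern}
If $M$ is of class $C^{k,\alpha}$, then $\|u\|_{C^{k,\alpha}(M)}\leq C\lambda^C\|u\|_{L^2(M)}$ for all $u\in E_\lambda$ and $\lambda\geq1$.
\end{lem}

\begin{proof}
By Schauder theory for the Robin problem, the eigenfunctions belong to $C^{k,\alpha}$. Hence the supremum $a$ of $\|u\|_{C^{k,\alpha}}$ over the $L^2$ unit ball of $E_\lambda$ is finite. By interpolation, $\|u\|_{C^{k-1,\alpha}}\leq Ca^\theta$ on this ball, for some $\theta<1$. The ball is invariant under $\lambda^{-1}\Lambda$. The Schauder estimate for the Neumann problem and the maximum principle thus give
\[
\|u\|_{C^{k,\alpha}}\leq C\big(\|\Lambda u\|_{C^{k-1,\alpha}}+\|u\|_{C^0}\big)\leq C\lambda a^\theta.
\]
Therefore $a\leq C\lambda^{1/(1-\theta)}$.
\end{proof}

\subsection{Dependence on the Domain}

\begin{lem}\label{lem:hol}
Let $M$ be smooth and $m>n/2+3$. Then $F\mapsto\Lambda_F$ extends to a bounded holomorphic map from a neighbourhood of $\iota$ in $H^m(M;\C^{n+1})$ to $\mathcal L(H^m,H^{m-1})$. If $\chi\in C^\infty(M)$ has harmonic extension $W$ and $h\in H^m$, then Hadamard's formula holds:
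\begin{equation}\label{eq:shape}
\frac d{dt}\Big|_{t=0}\Lambda_{\iota+th\nu}\chi=-\Lambda(h\Lambda\chi)+h\,\nu\cdot D^2W\nu-\nabla_Th\cdot\nabla_T\chi.
\end{equation}
\end{lem}

\begin{proof}
Let $T\in H^{m+1/2}(\Omega)$ be the componentwise harmonic extension of $F$. It is $C^1$-close to the identity, so for real $F$ it is a diffeomorphism onto the perturbed domain. The matrices $J:=(DT)^{-1}$ and $a:=\det(DT)JJ^{\top}$ depend holomorphically on $F$ in the algebra $H^{m-1/2}(\Omega)$. Hence so does the operator
\[
H^{m+1/2}(\Omega)\to H^{m-3/2}(\Omega)\times H^m(M),\qquad V\mapsto\big(\dv(a\nabla V),V|_M\big).
\]
It is invertible for $F=\iota$, and thus for nearby $F$. If $V$ is the preimage of $(0,\chi)$, then
\[
\Lambda_F\chi=\frac{J^\top\nu\cdot J^\top\nabla V}{\sqrt{J^\top\nu\cdot J^\top\nu}}\in H^{m-1}(M),
\]
where the products are bilinear. This proves the first claim.

Now let $F=\iota+th\nu$, and denote derivatives at $t=0$ by dots. The function $\dot W:=\dot V-\dot T\cdot\nabla W$ is the derivative of the harmonic functions $V\circ T^{-1}$. It is therefore harmonic, and its trace is $-h\Lambda\chi$. The derivative of the pulled back gradient $J^\top\nabla V$ is $\nabla\dot W+D^2W\,\dot T$, and that of the unit normal is $-\nabla_Th$. Since $\dot T=h\nu$ on $M$, formula \eqref{eq:shape} follows.
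\end{proof}

\begin{thebibliography}{ARRV09}

\bibitem[ARRV09]{ARRV} G. Alessandrini, L. Rondi, E. Rosset and S. Vessella. The stability for the Cauchy problem for elliptic equations. \emph{Inverse Problems} 25:123004, 2009.

\bibitem[Ang90]{Ang} S. B. Angenent. Nonlinear analytic semiflows. \emph{Proc. Roy. Soc. Edinburgh Sect. A} 115:91--107, 1990.

\bibitem[BL15]{BL} K. Bellova and F.-H. Lin. Nodal sets of Steklov eigenfunctions. \emph{Calc. Var. Partial Differential Equations} 54, 2015. arXiv:1402.4323.

\bibitem[CV23]{CV} F. Cakoni and M. S. Vogelius. Singularities almost always scatter: regularity results for non-scattering inhomogeneities. \emph{Comm. Pure Appl. Math.} 76, 2023.

\bibitem[Car22]{Car} D. Cardona. Spectral inequalities for elliptic pseudo-differential operators on closed manifolds. arXiv:2209.10690v1, 2022.

\bibitem[DS15]{DS} D. De Silva and O. Savin. A note on higher regularity boundary Harnack inequality. \emph{Discrete Contin. Dyn. Syst.} 35, 2015.

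\bibitem[DF88]{DF} H. Donnelly and C. Fefferman. Nodal sets of eigenfunctions on Riemannian manifolds. \emph{Invent. Math.} 93:161--183, 1988.

\bibitem[JL99]{JL} D. Jerison and G. Lebeau. Nodal sets of sums of eigenfunctions. In \emph{Harmonic Analysis and Partial Differential Equations}, 223--239. University of Chicago Press, 1999.

\bibitem[KNS78]{KNS} D. Kinderlehrer, L. Nirenberg and J. Spruck. Regularity in elliptic free boundary problems I. \emph{J. Analyse Math.} 34:86--119, 1978.

\bibitem[LR95]{LR} G. Lebeau and L. Robbiano. Contr\^ole exact de l'\'equation de la chaleur. \emph{Comm. Partial Differential Equations} 20:335--356, 1995.

\bibitem[LZ98]{LZ} G. Lebeau and E. Zuazua. Null-controllability of a system of linear thermoelasticity. \emph{Arch. Rational Mech. Anal.} 141:297--329, 1998.

\bibitem[Lie13]{Lie} G. M. Lieberman. \emph{Oblique Derivative Problems for Elliptic Equations}. World Scientific, 2013.

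\bibitem[Mor66]{Mor} C. B. Morrey. \emph{Multiple Integrals in the Calculus of Variations}. Springer, 1966.

\bibitem[Pee59]{Pee} J. Peetre. Une caract\'erisation abstraite des op\'erateurs diff\'erentiels. \emph{Math. Scand.} 7:211--218, 1959; rectification, 8:116--120, 1960.

\bibitem[RS16]{RS} A. Rainer and G. Schindl. Equivalence of stability properties for ultradifferentiable function classes. \emph{RACSAM} 110, 2016.

\bibitem[R\"ul17]{Ru} A. R\"uland. On quantitative unique continuation properties of fractional Schr\"odinger equations: doubling, vanishing order and nodal domain estimates. \emph{Trans. Amer. Math. Soc.} 369, 2017. Numbering as in the arXiv version.

\bibitem[SS21]{SS} M. Salo and H. Shahgholian. Free boundary methods and non-scattering phenomena. \emph{Res. Math. Sci.} 8, 2021.

\bibitem[WZ24]{WZ} X. Wang and C. Zhang. A few sharp estimates of harmonic functions with applications to Steklov eigenfunctions. arXiv:2412.13955, 2024.

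\bibitem[Wil81]{Wil} S. A. Williams. Analyticity of the boundary for Lipschitz domains without the Pompeiu property. \emph{Indiana Univ. Math. J.} 30:357--369, 1981.

\bibitem[Zel14]{Zel} S. Zelditch. Measure of nodal sets of analytic Steklov eigenfunctions. arXiv:1403.0647, 2014.

\bibitem[Zhu15]{Zhu} J. Zhu. Doubling property and vanishing order of Steklov eigenfunctions. \emph{Comm. Partial Differential Equations} 40, 2015. arXiv:1407.1448.

\end{thebibliography}
\end{document}
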